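\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{question}{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
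\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fl}{Fl}

\title{Disconnected stability manifolds of some Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the space of Bridgeland stability conditions on a high power of the Hirzebruch surface $\F_1$, or on a large full flag variety, has infinitely many connected components, even modulo autoequivalences. The components are distinguished by their fields of moduli, and every number field occurs on some of these varieties.
\end{abstract}

\maketitle

\section{Introduction}

To a smooth complex projective variety $X$, Bridgeland \cite{Br} attached a complex manifold $\Stab(X)$ which parametrizes stability conditions on the derived category $D^b(X)$. Its local structure is simple, but little is known about its global topology. Usually one builds some stability conditions by hand and studies the connected component which contains them. It is much harder to decide whether there are other components.

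A folklore expectation is that there are none, and that $\Stab(X)$ is even contractible. For curves this is a theorem of Bridgeland \cite{Br}, Okada \cite{Ok} and Macr\`i \cite{Ma}. For surfaces there is supporting evidence in the work of Bridgeland \cite{BrK3}, Li \cite{Li}, and Fu, Li and Zhao \cite{FLZ}, and for quivers in the work of Dimitrov and Katzarkov \cite{DK}, and Qiu and Woolf \cite{QW}. In the other direction, Dell \cite{Dell} found special components for certain free quotients, so that a single non-geometric stability condition on such a quotient makes its stability manifold disconnected. Outside algebraic geometry, Chang, Haiden and Schroll \cite{CHS} used branched coverings to separate full exceptional collections in Fukaya categories of surfaces, whose stability conditions are described by Haiden, Katzarkov and Kontsevich \cite{HKK}. Since an autoequivalence may move one component to another, the weakest reasonable form of the expectation is the following.

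\begin{question}
Let $X$ be a smooth projective variety. Do the autoequivalences of $D^b(X)$ act transitively on the connected components of $\Stab(X)$? Is this true at least for Fano varieties with a full exceptional collection, for example toric or homogeneous ones?
\end{question}

We show that the answer is negative in both of these classes. Let $\F_1$ be the blow-up of $\P^2$ at a point, so that $\F_1^k$ is a toric Fano variety, and let $\Fl_n$ be the variety of full flags in $\C^n$. Autoequivalences are exact, and $\C$-linear unless stated otherwise.

\begin{theorem}\label{main}
Let $X=\F_1^k$, or let $X=\Fl_n$ with $n\ge 3k$. If $k\ge 10$, the group of autoequivalences of $D^b(X)$ has more than one orbit on $\pi_0(\Stab(X))$. There is an integer $k_0$ such that for $k\ge k_0$ it has infinitely many orbits.
\end{theorem}

The orbits are separated by an arithmetic invariant. Suppose that $X$ and some full exceptional collection on it are defined over $\Q$. Base change along a field automorphism $\tau\in\Aut(\C)$ gives an exact, non-linear autoequivalence $E\mapsto E^\tau$ of $D^b(X)$, which is the identity on $K_0(X)$. Hence $\Aut(\C)$ acts on $\Stab(X)$: it transports the semistable objects and keeps the central charge.

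\begin{definition}
Let $K\subset\C$ be a number field. An object, an exceptional collection or a stability condition has \emph{field of moduli} $K$ if its stabilizer in $\Aut(\C)$ is $\Aut(\C/K)$. Here objects are taken up to isomorphism, and a collection is fixed when each of its members is. A component of $\Stab(X)$ has field of moduli $K$ if each of its points does.
\end{definition}

Different number fields give different subgroups of $\Aut(\C)$. Thus Theorem \ref{main} follows from the next, more precise statement.

\begin{theorem}\label{fields}
For every number field $K\subset\C$ there is an integer $k(K)$ with the following property. If $X$ is as in Theorem \ref{main} and $k\ge k(K)$, then $\Stab(X)$ has a component $\Sigma$ such that $\Phi(\Sigma)$ has field of moduli $K$ for every autoequivalence $\Phi$. One can take $k(\Q)=1$, $k(\Q(\sqrt{-3}))=10$, and one and the same value $k(K)=k_0$ for all cyclotomic fields $K$.
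\end{theorem}

The number $k_0$ is the number of vertices in any triangulation of an explicit closed $3$-manifold. Our arguments say nothing about $\P^n$, or about the contractibility of individual components. It seems likely that the uniformity in Theorem \ref{fields} is not special to cyclotomic fields.

\begin{conjecture}
The integer $k(K)$ can be chosen independently of $K$.
\end{conjecture}

Let us fix the conventions and describe the method. On our varieties $K_0(X)$ is a lattice and coincides with the numerical Grothendieck group. Stability conditions are required to satisfy the support property with respect to it. The topology of $\Stab(X)$ is defined in terms of phases and masses of objects, so every exact autoequivalence, linear or not, acts by a homeomorphism. We will use Bridgeland's deformation theorem.

\begin{proposition}[{\cite[Theorem 1.2]{Br}, see also \cite[Appendix A]{BMS}}]\label{bridgeland}
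The space $\Stab(X)$ is Hausdorff, and the central charge defines a local homeomorphism $\Stab(X)\to\Hom(K_0(X),\C)$.
\end{proposition}

It implies that stabilizers in $\Aut(\C)$ are constant on components. Every full exceptional collection gives a stability condition, so we have to find full exceptional collections with prescribed fields of moduli.

We find them first for posets. A representation of a finite poset $P$ is a functor from $P$ to finite-dimensional complex vector spaces, and $D^b(P)$ denotes the bounded derived category of representations. The indecomposable projectives $\Pi_x$, $x\in P$, are given by $\Pi_x(y)=\C$ for $y\ge x$ and $\Pi_x(y)=0$ otherwise. In a suitable order they form a full exceptional collection defined over $\Q$. The group $\Aut(\C)$ acts on $D^b(P)$, and fields of moduli are defined as before. The passage from posets to varieties uses the following notion.

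\begin{definition}
A \emph{$k$-cube} on $X$ is a family of objects $L_I$, $I\subset\{1,\dots,k\}$, which are among the members of a full exceptional collection defined over $\Q$, such that
$$
\RHom(L_I,L_J)=\begin{cases}\C, & \text{if } I\subset J,\\ 0, & \text{otherwise,}\end{cases}
$$
and such that every composition of nonzero morphisms $L_I\to L_J\to L_{J'}$ is nonzero.
\end{definition}

\begin{lemma}\label{reduction}
Let $X$ be a smooth Fano variety defined over $\Q$ which has a $k$-cube. Assume that all line bundles on $X$, and at least one element in each component of $\Aut(X)$, are defined over $\Q$. Let $P$ be a family of subsets of $\{1,\dots,k\}$ ordered by inclusion, and suppose that $D^b(P)$ has a full exceptional collection with field of moduli $K$. Then $\Stab(X)$ has a component $\Sigma$ such that $\Phi(\Sigma)$ has field of moduli $K$ for every autoequivalence $\Phi$.
\end{lemma}

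This lemma is proved in Section \ref{secinv}. When $K$ is cyclotomic, $P$ is the face poset of a fixed $3$-manifold and the collection is obtained by twisting along a rigid local system (Section \ref{seccyc}). For arbitrary $K$ we start with one exceptional object coming from a plane configuration, and produce a full collection from it by means of external tensor products (Section \ref{secgen}). The cubes are constructed in Sections \ref{sectoric} and \ref{secflag}, and the value $10$ is obtained in the Appendix.

\section{Invariant stability conditions}\label{secinv}

In this section $X$ satisfies the assumptions of Lemma \ref{reduction}. Stability conditions invariant under a group were studied by Polishchuk \cite{Po} and by Macr\`i, Mehrotra and Stellari \cite{MMS}. The argument of the first lemma was applied by Dell \cite{Dell} to tensor products with torsion line bundles. It does not require linearity.

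\begin{lemma}\label{clopen}
Let $\Phi$ be an exact, not necessarily linear, autoequivalence of $D^b(X)$ acting trivially on $K_0(X)$. Then its fixed locus in $\Stab(X)$ is a union of connected components.
\end{lemma}
\begin{proof}
The fixed locus is closed because $\Stab(X)$ is Hausdorff. Let $\sigma$ be a fixed point. By Proposition \ref{bridgeland} it has an open neighbourhood $U$ on which the central charge map is injective. If $\sigma'\in U\cap\Phi^{-1}(U)$, then $\sigma'$ and $\Phi(\sigma')$ lie in $U$ and have the same central charge, so they coincide. Hence the fixed locus is open.
\end{proof}

\begin{lemma}\label{heart}
For every full exceptional collection $E_1,\dots,E_r$ on $X$ there is $\sigma\in\Stab(X)$ such that an autoequivalence $\Phi$ as in Lemma \ref{clopen} fixes $\sigma$ if and only if $\Phi(E_i)\cong E_i$ for all $i$.
\end{lemma}
\begin{proof}
After shifting the objects we may assume that $\Ext^{\le 0}(E_i,E_j)=0$ for $i\ne j$. The extension closure $\mathcal H$ of such a collection is the heart of a bounded t-structure \cite[Lemma 3.14]{Ma}. The classes $[E_i]$ form a basis of $K_0(X)$, and the class of an object of $\mathcal H$ has nonnegative coordinates in this basis. Put $Z(E_i)=\sqrt{-1}$ for all $i$. All nonzero objects of $\mathcal H$ are then semistable of phase $1/2$, and on their classes $|Z|$ is the $\ell^1$-norm. So $\sigma=(Z,\mathcal H)$ is a stability condition with the support property.

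Now $\Phi$ fixes $\sigma$ exactly when $\Phi(\mathcal H)=\mathcal H$. This certainly holds if $\Phi$ fixes every $E_i$. Conversely, if it holds, then $\Phi(E_i)$ is an object of $\mathcal H$ of class $[E_i]$, and the only such object is $E_i$.
\end{proof}

The rigidity statement below is well known.

\begin{lemma}\label{rigid}
If $E$ is exceptional and $g$ lies in the identity component $G$ of $\Aut(X)$, then $g^*E\cong E$.
\end{lemma}
\begin{proof}
Let $m\colon X\times G\to X$ be the action and $p\colon X\times G\to G$ the projection. The perfect complex $R=Rp_*R\mathcal{H}om(E\boxtimes\O_G,m^*E)$ has fibre $\C$ at the identity, so it is a line bundle near the identity. The evaluation $E\boxtimes R\to m^*E$ is an isomorphism over the identity, hence over a neighbourhood of it, as $p$ is proper. Thus the stabilizer of $E$ is an open subgroup of the connected group $G$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reduction}]
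Choose nonzero morphisms $s_I\colon L_\emptyset\to L_I$ over $\Q$. For $I\subset J$ there is a unique morphism $L_I\to L_J$ carrying $s_I$ to $s_J$, and these morphisms are closed under composition. For $x\in P$ let $M_x=L_I$, where $I$ is the complement of the subset $x$. Then the $M_x$ form a strong exceptional collection, and the algebras $\End(\bigoplus M_x)$ and $\End(\bigoplus\Pi_x)$ are isomorphic over $\Q$. By tilting \cite{Bo} we get a fully faithful functor
$$
\iota\colon D^b(P)\to D^b(X),\qquad \iota(\Pi_x)=M_x,
$$
which is defined over $\Q$. In particular $\iota(F^\tau)\cong\iota(F)^\tau$.

The $M_x$ belong to a full exceptional collection defined over $\Q$. Mutating the other members to the left of them, we obtain a semiorthogonal decomposition
$$
D^b(X)=\la F_1,\dots,F_s,\iota D^b(P)\ra
$$
with exceptional objects $F_j$ defined over $\Q$. Together with the image of the given collection in $D^b(P)$, the $F_j$ form a full exceptional collection on $X$ with field of moduli $K$. Let $\sigma$ be the stability condition attached to it by Lemma \ref{heart}. It has field of moduli $K$. Let $\Sigma$ be its component.

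Since $X$ is Fano, the autoequivalences of $D^b(X)$ are generated by shifts, twists by line bundles and automorphisms of $X$ \cite{BO}. By our assumptions each of them can therefore be written as $\Phi=\Phi_0\circ g^*$, where $\Phi_0$ is defined over $\Q$ and $g$ is in the identity component of $\Aut(X)$. By Lemma \ref{rigid} the functor $g^*$ fixes all exceptional objects, so it acts trivially on $K_0(X)$ and fixes $\sigma$ by Lemma \ref{heart}. The action of $\Phi_0$ on $\Stab(X)$ commutes with $\Aut(\C)$. Hence $\Phi(\sigma)=\Phi_0(\sigma)$ has field of moduli $K$. Applying Lemma \ref{clopen} to each $\tau\in\Aut(\C)$, we see that the same is true for all points of $\Phi(\Sigma)$.
\end{proof}

Finally we recall how to compute in $D^b(P)$. The normalized bar resolution of a representation $V$ has terms $\bigoplus_{x_0<\dots<x_j}V(x_0)\otimes\Pi_{x_j}$. Therefore, for a representation $W$, the complex $\RHom(V,W)$ is represented by
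\begin{equation}\label{bar}
C^j(V,W)=\bigoplus_{x_0<\dots<x_j}\Hom(V(x_0),W(x_j))
\end{equation}
with the usual alternating differential.

\section{Case $K=\Q(\lambda)$, $\lambda$ a root of unity}\label{seccyc}

Let $\Gamma$ be the group of affine transformations of $\R^3$ generated by
$$
a(x,y,z)=(x+1,y,z+4y),\quad b(x,y,z)=(x,y+1,z),\quad c(x,y,z)=(-x,-y,z+1).
$$
They satisfy
\begin{equation}\label{relations}
cac^{-1}=a^{-1},\qquad cbc^{-1}=b^{-1},\qquad ab=c^4ba.
\end{equation}
These relations imply that $c^2$ is central and that every word can be brought to the form $b^ja^ic^l$. With $\epsilon=(-1)^l$ we have
$$
b^ja^ic^l(x,y,z)=(\epsilon x+i,\ \epsilon y+j,\ z+l+4i\epsilon y).
$$
Different triples $(i,j,l)$ give different maps, so \eqref{relations} is a presentation of $\Gamma$.

If $l$ is even, the above map has a fixed point only for $i=j=l=0$. If $l$ is odd, a fixed point would give $2y=j$ and $l=2ij$, which is impossible. So the action is free. It preserves orientation, and the subgroup $\Gamma'=\la a,b,c^2\ra$ of index two acts properly with fundamental domain $[0,1]^2\times[0,2]$. Hence $M=\R^3/\Gamma$ is a closed connected oriented $3$-manifold with fundamental group $\Gamma$.

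Fix a triangulation of $M$. Let $k_0$ be the number of its vertices and $P$ the poset of its nonempty simplices. It is a family of subsets of $\{1,\dots,k_0\}$.

Given a root of unity $\lambda$, put $q=\lambda^4$ and let $N$ be the order of $q$. On the vector space with basis $e_j$, $j\in\Z/N$, the operators
$$
a e_j=q^je_j,\qquad b e_j=e_{j+1},\qquad c e_j=\lambda e_{-j}
$$
satisfy \eqref{relations}. They define a local system $V=V_\lambda$ of rank $N$ on $M$.

\begin{lemma}\label{localsystem}
The local system $V$ has field of moduli $\Q(\lambda)$, and $H^*(M,\End V)=\C\oplus\C[-3]$.
\end{lemma}
\begin{proof}
We have $V_\lambda^\tau=V_{\tau(\lambda)}$. The trace of $c$ is $\lambda$ for odd $N$ and $2\lambda$ for even $N$. This gives the first assertion.

The operators $a^ib^j$, $(i,j)\in(\Z/N)^2$, are eigenvectors for conjugation by $a$ and $b$, with eigenvalues $q^j$ and $q^{-i}$. So they form a basis of $\End V$, and the traceless part $\End_0V$ restricted to $\Gamma'$ is a sum of nontrivial characters of $\Gamma'/\la c^2\ra\cong\Z^2$. A nontrivial character of $\Z^2$ has no cohomology. Since $c^2$ is central, the Hochschild--Serre spectral sequence gives $H^*(\Gamma',\End_0V)=0$, and hence $H^*(M,\End_0V)=0$. By \eqref{relations} the abelianization of $\Gamma$ is finite, so $H^*(M,\C)=\C\oplus\C[-3]$ by Poincar\'e duality.
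\end{proof}

We regard $V$ as a representation of $P$: the space $V(x)$ consists of the sections of $V$ on the open star of the simplex $x$. Recall from Seidel and Thomas \cite{ST} that $V$ is called $3$-spherical if $\RHom(V,V)=\C\oplus\C[-3]$ and the composition
\begin{equation}\label{pairing}
\Ext^j(F,V)\otimes\Ext^{3-j}(V,F)\to\Ext^3(V,V)
\end{equation}
is a perfect pairing for all $F$ and $j$. In that case
$$
T_V(F)=\Cone(\RHom(V,F)\otimes V\to F)
$$
defines an autoequivalence \cite[Proposition 2.10]{ST}.

\begin{lemma}\label{spherical}
The object $V\in D^b(P)$ is $3$-spherical.
\end{lemma}
\begin{proof}
Chains in $P$ are the simplices of the barycentric subdivision of $M$, and all structure maps of $V$ are isomorphisms. So the complex $C^*(V,V)$ of \eqref{bar} is the simplicial cochain complex of this subdivision with coefficients in $\End V$. Lemma \ref{localsystem} gives the first condition, and the trace identifies $\Ext^3(V,V)$ with $H^3(M,\C)=\C$.

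The pairing \eqref{pairing} is natural in $F$. By the five lemma it suffices to check it for $F=\Pi_x$. We have $\RHom(\Pi_x,V)=V(x)$. Let $M_x$ be the complement of the open star of $x$. A chain $x_0<\dots<x_j$ contributes to $C^j(V,\Pi_x)$ exactly when $x_j\ge x$, that is, when the corresponding simplex does not lie in $M_x$. Moreover $M_x$ is a deformation retract of the complement of the barycentre of $x$. Therefore
$$
\Ext^*(V,\Pi_x)=H^*(M,M_x;V^\vee)=V(x)^\vee\otimes H^*(M,M_x;\C)=V(x)^\vee[-3].
$$
Under these identifications \eqref{pairing} is the tensor product of the evaluation $V(x)\otimes V(x)^\vee\to\C$ and the map $H^3(M,M_x;\C)\to H^3(M,\C)$. The latter is an isomorphism because $M$ is connected and oriented.
\end{proof}

We can now settle the cyclotomic case.

\begin{theorem}\label{cyclotomic}
There is a family $P$ of subsets of $\{1,\dots,k_0\}$ such that, for every cyclotomic field $K$, the category $D^b(P)$ has a full exceptional collection with field of moduli $K$.
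\end{theorem}
\begin{proof}
Let $K=\Q(\lambda)$. By Lemma \ref{spherical} the objects $T_V(\Pi_x)$, $x\in P$, form a full exceptional collection. Since $T_V(\Pi_x)^\tau\cong T_{V^\tau}(\Pi_x)$, it is fixed by every $\tau$ which fixes $V$. Conversely, $T_V(\Pi_x)$ is the cone of a morphism $V^{\oplus N}[-3]\to\Pi_x$, so its cohomology in degree $2$ is $V^{\oplus N}$. If $\tau$ fixes $T_V(\Pi_x)$, then $V^\tau\cong V$ by the Krull--Schmidt theorem. We conclude by Lemma \ref{localsystem}.
\end{proof}

\section{Case $K=\Q(\alpha)$, $\alpha$ any algebraic number}\label{secgen}

Here we use von Staudt's method of encoding equations by points and lines, as in the work of Mac Lane \cite{ML} and Mn\"ev \cite{Mn}.

By a \emph{construction} we mean a finite list of points and lines in $\P^2$, defined over $\Q$ and depending on a parameter $t$, of the following kind. The first four entries are constant points in general position. One later entry is a point on an earlier line, and $t$ is its affine coordinate on that line. Every other entry is the line joining two earlier points or the point of intersection of two earlier lines. We record only the incidences used in these steps, together with one further incidence between a point and a line of the list, called the \emph{closing incidence}. Different entries are allowed to coincide in $\P^2$.

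A construction is \emph{regular at} $\alpha$ if for $t=\alpha$ the two points or lines used in each step are distinct, and the closing incidence, as an equation in $t$, has a simple root at $\alpha$.

\begin{lemma}\label{staudt}
For every algebraic number $\alpha$ there is a construction regular at $\alpha$.
\end{lemma}
\begin{proof}
Use affine coordinates $x,y$. Begin with $(0,0)$, $(1,1)$ and the points at infinity of the two axes. Draw the axes, the line at infinity and the lines $y=x$ and $x=1$, and take $(t,0)$ as the variable point. We can draw the parallel to a given affine line through a given affine point, by intersecting the line with the line at infinity and joining the result to the point. These two steps never degenerate.

From $(0,s)$ we obtain $(0,s+1)$ by moving parallel to $y=x$ as far as the line $x=1$ and returning horizontally to the $y$-axis. The reverse path gives $(0,s-1)$. So all points $(0,s)$ with $s\in\Z$ are available. Given $(0,r)$ and $(0,s)$, we obtain successively the point $(1,r)$, the lines $y=rx$ and $y=rx+s$, and the points $(t,rt+s)$ and $(0,rt+s)$. None of these steps degenerates for any value of $r,s,t$.

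Let $f\in\Z[t]$ be an irreducible polynomial with root $\alpha$. By Horner's rule we construct $(0,f(t))$. As the closing incidence we require this point to lie on the $x$-axis.
\end{proof}

To a construction we attach a poset $P$. Its elements are the entries of the list and one maximal element $\top$, and a point $p$ is smaller than a line $\ell$ when their incidence is recorded. If the construction is regular at $\alpha$, we define a representation $V_\alpha$ of $P$ by setting $t=\alpha$, assigning $W=\C^3$ to $\top$, and assigning to each point and line the corresponding subspace of $W$.

\begin{lemma}\label{configuration}
The object $V=V_\alpha$ of $D^b(P)$ is exceptional and has field of moduli $\Q(\alpha)$.
\end{lemma}
\begin{proof}
The constant representation $\underline W$ is injective, contains $V$, and satisfies $\Hom(V,\underline W)=\End W$. The quotient $\underline W/V$ vanishes at $\top$. Using \eqref{bar} for this quotient, we find that $\RHom(V,V)$ is represented by the complex
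$$
\End W\longrightarrow\bigoplus_{x\ne\top}\Hom(V(x),W/V(x))\xrightarrow{\ d\ }\bigoplus_{p<\ell}\Hom(V(p),W/V(\ell))
$$
in degrees $0,1,2$. The middle term is the space of first order deformations of all the points and lines, and $\ker d$ consists of the deformations which preserve the recorded incidences.

An endomorphism of $W$ preserving four points in general position is a scalar, so $H^0=\C$. Modulo $\End W$, an element of $\ker d$ may be assumed to fix the first four points. It replaces $\alpha$ by $\alpha+\beta\varepsilon$ for some $\beta\in\C$, where $\varepsilon^2=0$. Since no step degenerates, all other entries are those of the construction with $t=\alpha+\beta\varepsilon$. The closing incidence forces $\beta=0$, because $\alpha$ is a simple root. Thus $H^1=0$.

If $m$ entries are obtained by joining and intersecting, then there are $m+5$ entries and $2m+2$ recorded incidences. The Euler characteristic of the complex is $9-2(m+5)+(2m+2)=1$. Hence $H^2=0$, and $V$ is exceptional.

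Finally $V_\alpha^\tau=V_{\tau(\alpha)}$. An isomorphism $V_\alpha\cong V_{\tau(\alpha)}$ preserves the first four points, so it is a scalar on $W$. Looking at the variable point, we see that it exists only if $\tau(\alpha)=\alpha$.
\end{proof}

We do not know whether $V_\alpha$ belongs to a full exceptional collection. We avoid this difficulty by enlarging the poset. Let $[3]$ be the chain $1<2<3$ and put $\T=D^b(P)$. For $F\in\T$ and $u\in D^b([3])$ we have the external product $F\boxtimes u\in D^b(P\times[3])$, and the K\"unneth formula reads
$$
\RHom(F\boxtimes u,F'\boxtimes u')=\RHom(F,F')\otimes\RHom(u,u').
$$
The next lemma is an instance of the principle that an enhanced category is determined by its semiorthogonal components and their gluing bimodule \cite[Section 4]{KL}.

\begin{lemma}\label{gluing}
Let $\T=\la\T',\T''\ra$ be a semiorthogonal decomposition. Let $u,v\in D^b([3])$ be exceptional objects such that $\RHom(u,v)=\C$, with generator $\gamma\colon u\to v$. Then there is an equivalence $\Psi$ from $\T$ to the triangulated subcategory of $D^b(P\times[3])$ generated by $\T'\boxtimes u$ and $\T''\boxtimes v$. If $F''\to F\to F'\xrightarrow{\delta}F''[1]$ is the decomposition triangle of $F$, then
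\begin{equation}\label{psi}
\Psi(F)\cong\Cone(\delta\boxtimes\gamma)[-1].
\end{equation}
\end{lemma}
\begin{proof}
Represent all objects by bounded complexes of projectives, and $\gamma$ by a chain map. Let $\mathcal D$ be the dg category whose set of objects is the disjoint union of those of $\T'$ and $\T''$. Its morphism complexes are the usual ones, except that the acyclic complexes of morphisms from $\T''$ to $\T'$ are replaced by zero.

There is a tautological dg functor from $\mathcal D$ to complexes on $P$. There is a second dg functor, to complexes on $P\times[3]$, which sends $F'\in\T'$ to $F'\boxtimes u$ and $F''\in\T''$ to $F''\boxtimes v$. It sends a morphism $\phi$ within $\T'$ or within $\T''$ to $\phi\boxtimes\mathrm{id}$, and a morphism $\phi$ from $\T'$ to $\T''$ to $\phi\boxtimes\gamma$. Both functors are quasi-isomorphisms on morphism complexes, the second by the K\"unneth formula. So each identifies the homotopy category of the pretriangulated hull of $\mathcal D$ with the triangulated subcategory generated by its image \cite{BK}. This gives $\Psi$, and \eqref{psi} follows from $F\cong\Cone(\delta)[-1]$.
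\end{proof}

\begin{lemma}\label{three}
If $D^b(P)$ contains an exceptional object $E$ with field of moduli $K$, then $D^b(P\times[3])$ has a full exceptional collection with field of moduli $K$.
\end{lemma}
\begin{proof}
Put $\B=\la E\ra$, $\A=\B^\perp$ and $\A'={}^\perp\B$, so that $\T=\la\A,\B\ra=\la\B,\A'\ra$. For $i\le j$ let $U_{ij}$ be the indecomposable representation of $[3]$ supported on $\{i,\dots,j\}$. For any representation $U$ of $[3]$ we have
\begin{equation}\label{interval}
\RHom(U_{ij},U)=[\,U(i)\to U(j+1)\,]
\end{equation}
in degrees $0$ and $1$, where $U(4)=0$. Hence the $U_{ij}$ are exceptional, and Lemma \ref{gluing} applies to the pairs $(U_{12},U_{23}[1])$, $(U_{13},U_{11})$ and $(U_{22},U_{33}[1])$. Choosing the generators $\gamma$ over $\Q$, we get equivalences $\Psi_1,\Psi_2,\Psi_3$ from $\T$ to
\begin{gather*}
\T_1=\la\A\boxtimes U_{12},\ \B\boxtimes U_{23}\ra,\\
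\T_2=\la\B\boxtimes U_{13},\ \A'\boxtimes U_{11}\ra,\qquad
\T_3=\la\B\boxtimes U_{22},\ \A'\boxtimes U_{33}\ra.
\end{gather*}

\noindent Step 1. We have $\RHom(\T_j,\T_i)=0$ for $j>i$.

The terms involving $\RHom(\B,\A)$ or $\RHom(\A',\B)$ vanish because of the first K\"unneth factor. In the remaining terms the second factor is $\RHom(u,u')$, where $(u,u')$ is one of the following pairs:
\begin{align*}
&(U_{13},U_{23}),\ (U_{22},U_{23}),\ (U_{11},U_{12}),\ (U_{33},U_{12}) &&\text{for } i=1,\\
&(U_{22},U_{13}),\ (U_{22},U_{11}),\ (U_{33},U_{11}) &&\text{for } i=2.
\end{align*}
All seven vanish by \eqref{interval}.

\medskip
\noindent Step 2. The subcategories $\T_1,\T_2,\T_3$ generate $D^b(P\times[3])$.

Let $\mathcal S$ be the subcategory they generate. Since $U_{23},U_{13},U_{22}$ generate $D^b([3])$, it contains $\B\boxtimes u$ for all $u$. Then it contains $\T\boxtimes U_{12}$, $\T\boxtimes U_{11}$ and $\T\boxtimes U_{33}$. Since $U_{12},U_{11},U_{33}$ also generate $D^b([3])$, the category $\mathcal S$ contains all external products, and in particular all indecomposable projectives.

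\medskip
\noindent Step 3. The objects $\Psi_i(\Pi_x)$, which by Steps 1 and 2 form a full exceptional collection, have the required common stabilizer.

Suppose that $\tau$ fixes $E$. Then it preserves $\A,\B,\A'$ and carries each decomposition triangle of $\Pi_x$ to an isomorphic triangle. By \eqref{psi} it fixes every $\Psi_i(\Pi_x)$.

Conversely, suppose that $\tau$ fixes the collection. Then it preserves $\T_1$, so $E^\tau\boxtimes U_{23}\in\T_1$. By Step 1, for all $F\in\A'$ we have
$$
\RHom(F,E^\tau)\otimes\RHom(U_{33},U_{23})=0.
$$
The second factor is $\C$ by \eqref{interval}. So $E^\tau$ lies in $(\A')^\perp=\B$. Being exceptional, it is a shift of $E$. The two objects have cohomology in the same degrees, hence $E^\tau\cong E$.
\end{proof}

A poset with $k$ elements is isomorphic to a family of subsets of a $k$-element set, by the map $x\mapsto\{y\mid y\le x\}$. So Lemmas \ref{staudt}, \ref{configuration} and \ref{three} settle the general case.

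\begin{theorem}\label{general}
For every number field $K\subset\C$ there are an integer $k(K)$ and a family $P$ of subsets of $\{1,\dots,k(K)\}$ such that $D^b(P)$ has a full exceptional collection with field of moduli $K$.
\end{theorem}

\section{Case $X=\F_1^k$}\label{sectoric}

We take the split toric model of $X$ over $\Q$. All line bundles on it are defined over $\Q$. The group $\Aut(X)$ is generated by its identity component and the automorphisms of the fan \cite{De70}, and the latter are defined over $\Q$.

\begin{lemma}\label{toriccube}
There is a $k$-cube on $\F_1^k$.
\end{lemma}
\begin{proof}
Let $C\subset\F_1$ be the exceptional curve and $H$ the pullback of a line. Orlov's blow-up formula \cite{Or} gives the full exceptional collection $\O_C(-1),\O,\O(H),\O(2H)$. We have $R\Gamma(\O(C))=\C$ and $R\Gamma(\O(-C))=0$, and the exact sequence $0\to\O\to\O(C)\to\O_C(-1)\to0$ shows that
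$$
\O,\ \O(C),\ \O(H),\ \O(2H)
$$
is also a full exceptional collection. The $k$-fold external products of these bundles, ordered lexicographically, form a full exceptional collection on $X$ defined over $\Q$.

Let $L_I$ be the external product with factor $\O(C)$ in the positions $i\in I$ and $\O$ in the others. By the K\"unneth formula $\RHom(L_I,L_J)$ is $\C$ for $I\subset J$ and zero otherwise. A composition of nonzero morphisms of line bundles on a variety is nonzero.
\end{proof}

Now Lemma \ref{reduction} applies. We use it with the one-element poset for $K=\Q$, with Theorem \ref{cyclotomic} for cyclotomic fields, with Theorem \ref{general} for arbitrary fields, and with Lemma \ref{kantor} below for $\Q(\sqrt{-3})$. This proves the first half of our result.

\begin{theorem}
Theorems \ref{main} and \ref{fields} hold for $X=\F_1^k$.
\end{theorem}

\section{Case $X=\Fl_n$}\label{secflag}

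Let $0=W_0\subset W_1\subset\dots\subset W_n$ be the tautological flag and $Q_j=W_j/W_{j-1}$. The line bundles $Q_j$ generate the Picard group and are defined over $\Q$. The group $\Aut(X)$ is generated by $\mathrm{PGL}_n$ and the duality of flags \cite{De77}, which is defined over $\Q$.

\begin{lemma}
If $n\ge3k$, there is a $k$-cube on $\Fl_n$.
\end{lemma}
\begin{proof}
For $1\le i\le k$ put $N_i=Q_{3i-2}\otimes Q_{3i-1}^{-1}$, and let $N_I=\bigotimes_{i\in I}N_i$.

Let $\pi\colon X\to Y$ be the map which forgets $W_2,W_5,\dots,W_{3k-1}$. It is the fibre product of the $\P^1$-bundles $\P(W_{3i}/W_{3i-2})$ over the partial flag variety $Y$. The bundle $N_i$ has degree $1$ on the $i$-th factor of a fibre and degree $0$ on the other factors. By the projective bundle formula \cite{Or}, $D^b(X)$ has a semiorthogonal decomposition with components $\pi^*D^b(Y)\otimes N_I$. Kapranov's full exceptional collection on $Y$ \cite{Ka} is defined over $\Q$ and contains $\O_Y$. So the $N_I$ belong to a full exceptional collection on $X$ defined over $\Q$. If $I\not\subset J$, then $N_J\otimes N_I^{-1}$ has degree $-1$ on some factor of the fibres of $\pi$, and $\RHom(N_I,N_J)=0$.

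On the other hand, $N_S$ is the relative canonical bundle of the map $\rho_S$ which forgets the spaces $W_{3i-2}$, $i\in S$. This map is a fibre product of $|S|$ projective line bundles over a partial flag variety. Hence $R\rho_{S*}N_S=\O[-|S|]$ and $R\Gamma(X,N_S)=\C[-|S|]$, and a generator has nonzero restriction to each fibre of $\rho_S$. Let $\xi_i$ generate $H^1(X,N_i)$. By the K\"unneth formula the product $\prod_{i\in S}\xi_i$ has nonzero restriction to a fibre $(\P^1)^{|S|}$ of $\rho_S$, so it generates $H^{|S|}(X,N_S)$.

Put $L_I=N_I[\,|I|\,]$. For $I\subset J$ we get $\RHom(L_I,L_J)=\C$, with generator $\prod_{i\in J\setminus I}\xi_i$. Up to sign, a composition of such generators is again such a generator.
\end{proof}

Applying Lemma \ref{reduction} to the same posets as in Section \ref{sectoric}, we obtain the second half.

\begin{theorem}
Theorems \ref{main} and \ref{fields} hold for $X=\Fl_n$ with $n\ge3k$.
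\end{theorem}

\section{Appendix: Explicit construction in the case $K=\Q(\sqrt{-3})$}

The constructions of Lemma \ref{staudt} are long. For $K=\Q(\sqrt{-3})$ one can use instead the classical M\"obius--Kantor configuration of two mutually inscribed quadrilaterals, which also appears in \cite{ML}.

\begin{lemma}\label{kantor}
There is a family $P'$ of subsets of $\{1,\dots,10\}$ such that $D^b(P')$ has a full exceptional collection with field of moduli $\Q(\sqrt{-3})$.
\end{lemma}
\begin{proof}
Begin with the points
$$
a_1=(1:0:0),\quad a_2=(0:1:0),\quad a_3=(0:0:1),\quad a_4=(1:1:1)
$$
and the lines $a_1a_2$, $a_2a_3$, $a_3a_4$, $a_4a_1$. Take the variable point $b_1=(1:t:0)$ on $a_1a_2$. Then add, in turn, three lines and three points:
\begin{align*}
b_2&=b_1a_4\cap a_2a_3=(0:1-t:1),\\
b_3&=b_2a_1\cap a_3a_4=(1-t:1-t:1),\\
b_4&=b_3a_2\cap a_4a_1=(1-t:1:1).
\end{align*}
Finally draw $b_1a_3$, and take $b_4\in b_1a_3$ as the closing incidence. The coordinates show that the two points joined in each step are distinct. The two lines intersected in each step are distinct because no three of the $a_i$ are collinear. The closing incidence is the equation $t^2-t+1=0$. So the construction is regular at $\alpha=(1+\sqrt{-3})/2$.

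The list consists of eight points and eight lines. Each line is recorded as incident to exactly three points, and different lines give different triples. Sending a point to a singleton, a line to its triple, and $\top$ to the set of all points, we identify the associated poset $P$ with a family of subsets of an $8$-element set. The chain $[3]$ is a family of subsets of a $2$-element set. So $P'=P\times[3]$ is a family of subsets of a $10$-element set, and the assertion follows from Lemmas \ref{configuration} and \ref{three}.
\end{proof}

In particular, complex conjugation fixes one component of $\Stab(\F_1^{10})$ pointwise and fixes no point of another.

\end{document}
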